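\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\newcommand{\tHam}{\widetilde{\Ham}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cB}{{\mathcal B}}
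\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\dbot}{d_{\mathrm{bot}}}

\begin{document}

\title[Floer barcodes are $C^0$-continuous]
{Floer barcodes of Fano manifolds are $C^0$-continuous}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove that on every closed, simply connected, monotone symplectic
  manifold, the Floer barcode of a Hamiltonian diffeomorphism is a
  locally Lipschitz function for the $C^0$-distance.  The reason is
  that the filtered Floer homology of a $C^0$-small diffeomorphism is
  close to that of the identity after multiplication by a unit of the
  quantum homology ring.  It follows that the spectral norm is also
  locally Lipschitz whenever all homogeneous units come from the
  Seidel representation.  We verify this condition for monotone toric
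  manifolds, complete flag manifolds of type A, and Fano complete
  intersections whose index exceeds half their dimension.  This
  settles the $C^0$-continuity problem for the spectral norm on these
  manifolds, over every coefficient field.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the filtered Floer homology of a
Hamiltonian diffeomorphism that moves every point of a Fano manifold
by less than $\eps$, up to an error proportional to $\eps$.  Nothing
is assumed about the derivatives of the diffeomorphism or about the
isotopy that connects it to the identity.  The answer is given by a
single invertible quantum class.  We begin by recalling the invariants
involved.

Let $(M,\omega)$ be a closed connected symplectic manifold of
dimension $2n$.  It is called \emph{monotone} if
$[\omega] = \kappa\, c_1(M)$ for some $\kappa > 0$.  Every smooth
complex Fano variety is simply connected and carries a monotone
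K\"ahler form.  Let $\Ham(M)$ be the group of Hamiltonian
diffeomorphisms and $\tHam(M)$ its universal cover.  We write
$\varphi$ for the image in $\Ham(M)$ of an element
$\wt\varphi \in \tHam(M)$.  A Riemannian metric on $M$ defines the
\emph{$C^0$-distance}
\[
  d(\varphi,\varphi') = \max_{x \in M} \dist(\varphi(x),\varphi'(x)) \,,
\]
which satisfies $d(\varphi,\varphi') = d(\varphi'\varphi^{-1},\id)$.

Fix a coefficient field.  The Floer homology of $\wt\varphi$ is
isomorphic to the quantum homology of $M$, and it is filtered by the
action.  The level at which a quantum class $a$ first appears is the
\emph{spectral invariant} $c(a,\wt\varphi)$ of Viterbo, Schwarz, and
Oh \cite{viterbo, schwarz, oh}.  The \emph{spectral norm} is defined
by
\[
  \gamma(\varphi) = \inf_{\wt\varphi}
  \big( c([M],\wt\varphi) + c([M],\wt\varphi^{-1}) \big) \,,
\]
where the infimum is over all lifts of $\varphi$.  The filtered Floer
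groups themselves are recorded by the \emph{barcode} $\cB(\varphi)$, a
graded collection of intervals introduced by Polterovich and Shelukhin
and by Usher and Zhang \cite{polterovich.shelukhin, usher.zhang}.  It
is defined up to an overall shift of action and degree, and barcodes
are compared by the bottleneck distance $\dbot$.

Both invariants are built from a Hamiltonian function, and they are
continuous for Hofer's metric by construction.  The $C^0$-distance
gives no control of this function.  The following is therefore one of
the basic problems of $C^0$ symplectic topology; see
\cite{bhs, kawamoto, lsv} for discussions.

\begin{question}\label{question:main}
  Are the barcode $\cB(\varphi)$ and the spectral norm
  $\gamma(\varphi)$ continuous functions of $\varphi$ for the
  $C^0$-distance?
\end{question}

Continuity of the spectral norm was proved by Viterbo for $\R^{2n}$
\cite{viterbo}, by Seyfaddini for surfaces \cite{seyfaddini}, and by
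Buhovsky, Humili\`ere, and Seyfaddini for closed symplectically
aspherical manifolds \cite{bhs}.  Shelukhin proved it for projective
spaces \cite{shelukhin}, and Kawamoto for negatively monotone
manifolds \cite{kawamoto}.  Barcodes on surfaces were treated by
Le~Roux, Seyfaddini, and Viterbo \cite{lsv}.  In the other closed
cases the continuity of barcodes follows from that of the spectral
norm, by an inequality of Kislev and Shelukhin
\cite{kislev.shelukhin}.

For a general monotone manifold the strongest earlier result known to
us is Kawamoto's theorem that, when $\varphi$ is $C^0$-small,
$\gamma(\varphi)$ is close to an integer multiple of the minimal area
of a sphere \cite{kawamoto}.  On projective space the non-zero
multiples are excluded because the spectral norm is always smaller
than this area by a definite amount.  No such bound holds in general.

We answer Question~\ref{question:main} for barcodes on all simply
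connected monotone manifolds.  There is a constant $C$ such that
\[
  \dbot(\cB(\varphi),\cB(\varphi')) \leq C\, d(\varphi,\varphi')
\]
whenever $d(\varphi,\varphi')$ is small
(Corollary~\ref{cor:barcode}).  We also prove the corresponding
inequality
\[
  |\gamma(\varphi)-\gamma(\varphi')| \leq C\, d(\varphi,\varphi')
\]
for all monotone toric manifolds, all manifolds of complete flags in
$\C^r$, and monotone products of these.  The same holds for complete
intersections of complex dimension $n \geq 3$ and index greater than
$n/2$, including all quadrics, and for the Grassmannians of $\C^6$
(Corollary~\ref{cor:norm}).  In each case the invariant extends
continuously to Hamiltonian homeomorphisms.

Both results are obtained by replacing the fundamental class in the
definition of $\gamma$ with a class adapted to $\wt\varphi$.  We show
that for each $C^0$-small $\varphi$ there is a homogeneous unit $u$ in
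quantum homology such that
$c(u,\wt\varphi) + c(u^{-1},\wt\varphi^{-1})$ is small
(Theorem~\ref{thm:main}).  The proof starts as in
\cite{bhs, kawamoto}: the map $\varphi \times \varphi^{-1}$ is
modified so that it fixes a ball pointwise, and then, following
Seyfaddini \cite{seyfaddini}, it is composed with the flow of a small
Morse function whose critical points lie in this ball.  We observe
that monotonicity forces the maximum of a suitable Morse function to
be a Floer cycle, and that a product of zero energy makes its class
invertible (Proposition~\ref{prop:unit}).  This class is a pure tensor
for degree reasons (Lemma~\ref{lemma:split}), and $u$ is its first
factor.

Barcodes are insensitive to the choice of $u$, whereas for the
spectral norm we need $u$ to be the Seidel element of a Hamiltonian
loop.  Quantum homology over a field usually has far too many units
for this to be automatic.  It is therefore important that our unit is
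defined over the integral group ring of $H_2(M)$, where units can be
classified by unique factorization or by arithmetic.

We do not settle the continuity of the spectral norm on every Fano
manifold.  The first Grassmannian that escapes our argument is
$\Gr(2,5)$, whose quantum ring contains the golden ratio
(Example~\ref{example:gr25}).  It would also be interesting to remove
the assumption of simple connectivity, which we use to choose a Morse
function with no critical points of coindex one.

Section~\ref{sec:units} collects the facts from Floer theory that we
need, explains how units control barcodes and spectral norms, and
computes the units in our examples.  Section~\ref{sec:small}
constructs the unit of a $C^0$-small diffeomorphism and deduces the
main results.

\section{Quantum units}\label{sec:units}

\subsection{Quantum homology and Floer homology}

From now on $M$ is closed, simply connected, and monotone.  Set
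$\Gamma = H_2(M,\Z)/\text{torsion}$ and define $\la > 0$ by
$\omega(\Gamma) = \la\Z$.  Let $k$ be a field or $\Z$.  When $k = \Z$
we assume that $H_*(M,\Z)$ is torsion free.  The group ring
$\Lambda = k[\Gamma]$ is a Laurent polynomial ring with basis
$\{e^A : A \in \Gamma\}$, graded by $\deg e^A = 2c_1(A)$.  The
\emph{quantum homology ring} is the free $\Lambda$-module
\[
  \QH(M) = H_*(M,k) \otimes_k \Lambda
\]
with the quantum intersection product, in which curves of class $A$
are counted with weight $e^{-A}$.  The product has degree $-2n$ and
its identity element is $[M]$.  Monotonicity ensures that no
completion of $\Lambda$ is needed.  Our general reference for this
subsection is \cite[Ch.~11--12]{mcduff.salamon}.

All Hamiltonians are normalized to have mean value zero.  Suppose that
$\wt\varphi$ is generated by a non-degenerate Hamiltonian $H$.  The
Floer complex $\CF(\wt\varphi)$ has a $k$-basis of capped $1$-periodic
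orbits, where two cappings are identified if they differ by a torsion
class.  The action of an orbit $x$ with capping $w$ is
$\int_0^1 H_t(x(t))\,dt - \int_w \omega$.  Recapping makes
$\CF(\wt\varphi)$ a $\Lambda$-module, and multiplication by $e^A$ adds
$\omega(A)$ to the action and $2c_1(A)$ to the degree.  The
differential decreases the action.  We grade the complex so that
critical points of a $C^2$-small Morse function have their Morse
index.  The Floer homology is canonically isomorphic to $\QH(M)$, and
the pair-of-pants product
$\CF(\wt\varphi) \otimes \CF(\wt\psi) \to \CF(\wt\varphi\wt\psi)$
induces the quantum product.

A \emph{specialization} is a ring homomorphism
$\Lambda \to K[q,q^{-1}]$, where $K$ is a field, that maps $k$ into
$K$ and each $e^A$ into $K^\times q^{\omega(A)/\la}$.  It is
\emph{standard} if $e^A \mapsto q^{\omega(A)/\la}$.  There is also an
injective specialization: split $\Gamma = \ker(\omega) \oplus \Z$ and
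let $K$ be the fraction field of $k[\ker(\omega)]$.

Given a specialization, we extend scalars in all Floer complexes and
write $\QH_K(M)$ for the resulting quantum ring.  For a non-zero class
$a = \sum a_j q^j$ with $a_j \in H_*(M,K)$, set
$\nu(a) = \la \max\{ j : a_j \neq 0 \}$.  Let
$\HF^{<t}(\wt\varphi)$ be the homology of the subcomplex of action
less than $t$, and set
\[
  c(a,\wt\varphi) = \inf \{ t : a \text{ lies in the image of }
  \HF^{<t}(\wt\varphi) \to \QH_K(M) \} \,.
\]
These definitions extend to degenerate Hamiltonians by perturbation.
We use the following standard properties; see
\cite{oh, mcduff.salamon, kislev.shelukhin}.

\begin{fact}\label{fact:floer}
  {\rm(a)} There are associative products
  $\HF^{<s}(\wt\varphi) \otimes \HF^{<t}(\wt\psi) \to
  \HF^{<s+t}(\wt\varphi\wt\psi)$ lifting the quantum product.  In
  particular
  $c(ab,\wt\varphi\wt\psi) \leq c(a,\wt\varphi) + c(b,\wt\psi)$.

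  {\rm(b)} $\HF^{<s}(\id)$ is the subspace $\{\nu < s\}$ of
  $\QH_K(M)$, so $c(a,\id) = \nu(a)$.  For $s > 0$, multiplication by
  $[M] \in \HF^{<s}(\id)$ is the natural map
  $\HF^{<t}(\wt\varphi) \to \HF^{<s+t}(\wt\varphi)$.

  {\rm(c)} If $\wt\theta$ is generated by a Hamiltonian of absolute
  value at most $\delta$, then $c(a,\wt\theta\wt\varphi)$ and
  $c(a,\wt\varphi\wt\theta)$ differ from $c(a,\wt\varphi)$ by at most
  $\delta$.
\end{fact}

\begin{fact}[Seidel \cite{seidel}]\label{fact:seidel}
  Each $\ell \in \pi_1(\Ham(M)) \subset \tHam(M)$ has a Seidel element
  $S(\ell)$.  This is a homogeneous unit of $\QH(M)$, defined up to a
  factor $e^A$, and $S$ is a homomorphism modulo such factors.  The
  difference $c(S(\ell)\,a, \ell\wt\varphi) - c(a,\wt\varphi)$ is
  independent of $a$ and $\wt\varphi$.
\end{fact}

The spectral norm and the barcode over $K$ always refer to the
standard specialization.  The barcode of $\wt\varphi$ consists of the
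barcodes of the persistence modules $t \mapsto \HF_j^{<t}(\wt\varphi)$
for $j \in \Z$.  A change of lift shifts $t$ and $j$ by constants, and
$\cB(\varphi)$ is the class modulo such shifts.  The distance $\dbot$
is the supremum over $j$ of the bottleneck distances, minimized over
all shifts.  We work in the completion of the space of barcodes, where
$\cB(\varphi)$ is defined for degenerate $\varphi$ as well.

\subsection{General properties}

\begin{defn}
  Let $\cU(M)$ be the group of homogeneous units of $\QH(M)$, and let
  $\cS(M)$ be the subgroup of all elements $\pm e^A S(\ell)$.  Given a
  specialization and $u \in \cU(M)$, set
  \[
    \gamma_u(\wt\theta) = c(u,\wt\theta) + c(u^{-1},\wt\theta^{-1}) \,.
  \]
\end{defn}

For $u = [M]$, part (2) of the next lemma is the inequality of Kislev
and Shelukhin \cite{kislev.shelukhin}, and we follow their argument.

\begin{lemma}\label{lemma:control}
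  Use a standard specialization, and let $u \in \cU(M)$ and
  $\wt\theta \in \tHam(M)$.

  {\rm(1)} We have $\gamma_u(\wt\theta) \geq 0$, and
  $|c(a,\wt\theta) - c(u,\wt\theta) - \nu(u^{-1}a)| \leq
  \gamma_u(\wt\theta)$ for all $a \neq 0$.

  {\rm(2)} We have
  $\dbot(\cB(\theta\varphi),\cB(\varphi)) \leq
  \frac12 \gamma_u(\wt\theta)$ for all $\varphi \in \Ham(M)$.

  {\rm(3)} If $u \in \cS(M)$, then
  $\gamma(\theta) \leq \gamma_u(\wt\theta)$.
\end{lemma}
\begin{proof}
  Fact~\ref{fact:floer} gives
  \[
    \nu(u^{-1}a) - c(u^{-1},\wt\theta^{-1}) \leq c(a,\wt\theta) \leq
    c(u,\wt\theta) + \nu(u^{-1}a) \,,
  \]
  which proves (1).

  For (2), choose $s > c(u,\wt\theta)$ and
  $s' > c(u^{-1},\wt\theta^{-1})$, and lift $u$ and $u^{-1}$ to
  homogeneous classes $\xi \in \HF^{<s}(\wt\theta)$ and
  $\xi' \in \HF^{<s'}(\wt\theta^{-1})$.  Since $\HF^{<s+s'}(\id)$
  embeds in $\QH_K(M)$, we have $\xi\xi' = \xi'\xi = [M]$ in this
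  group.  Multiplication by $\xi$ and $\xi'$ therefore gives maps
  \[
    \HF^{<t}(\wt\varphi) \to \HF^{<t+s}(\wt\theta\wt\varphi)
    \quad\text{and}\quad
    \HF^{<t}(\wt\theta\wt\varphi) \to \HF^{<t+s'}(\wt\varphi)
  \]
  whose compositions in both orders are the natural maps.  After
  shifting the action by $(s-s')/2$ and the degree by $\deg(u)-2n$,
  they form an $(s+s')/2$-interleaving.  The stability theorem for
  persistence modules \cite{bauer.lesnick} now implies (2).

  Finally, $\gamma_u$ does not change when $u$ is multiplied by
  $\pm e^A$.  Since $\pi_1(\Ham(M))$ is central in $\tHam(M)$,
  Fact~\ref{fact:seidel} gives
  $\gamma_{S(\ell)}(\wt\theta) = \gamma_{[M]}(\ell^{-1}\wt\theta)$,
  which proves (3).
\end{proof}

The product $Y = M \times M$ with the form $\omega \oplus \omega$ is
simply connected and monotone, with the same constant $\la$.  Its
coefficient ring is $\Lambda_Y = k[\Gamma \oplus \Gamma]$.  A
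specialization for $Y$ restricts to one for each factor, and
$\QH_K(Y)$ is the graded tensor product over $K[q,q^{-1}]$ of the two
corresponding quantum rings.  Part (1) of the next lemma is the
product formula of Entov and Polterovich
\cite[\S5]{entov.polterovich}.

\begin{lemma}\label{lemma:kunneth}
  Fix a specialization for $Y$, let
  $\wt\varphi_1, \wt\varphi_2 \in \tHam(M)$ be non-degenerate, and set
  $\Pi = \wt\varphi_1 \times \wt\varphi_2$.

  {\rm(1)} For non-zero homogeneous classes we have
  $c(a_1 \otimes a_2, \Pi) = c(a_1,\wt\varphi_1) +
  c(a_2,\wt\varphi_2)$.

  {\rm(2)} For each non-zero homogeneous $U \in \QH_K(Y)$ there is a
  non-zero class $W = a_1 \otimes a_2$ of the same degree such that
  $c(W,\Pi) \leq c(U,\Pi)$.
\end{lemma}
\begin{proof}
  Call a direct sum or a basis \emph{orthogonal} if the action of
  every vector is the largest action of its components.  Each subspace
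  of a finite dimensional filtered vector space has an orthogonal
  complement.  Apply this to the boundaries inside the cycles, and to
  the cycles inside the chains, in each degree of $\CF(\wt\varphi_i)$,
  making the choices compatible with multiplication by $q$.  This
  writes $\CF(\wt\varphi_i)$ as an orthogonal sum of an acyclic
  complex and a complex $E_i$ with zero differential.  Choose a
  homogeneous orthogonal $K[q,q^{-1}]$-basis of $E_i$.

  For a product almost complex structure we have
  $\CF(\Pi) = \CF(\wt\varphi_1) \otimes \CF(\wt\varphi_2)$, and
  actions add.  This complex is the orthogonal sum of
  $E_1 \otimes E_2$ and an acyclic complex.  The spectral invariant of
  a class is therefore the action of its representative in
  $E_1 \otimes E_2$.  The products of the chosen basis vectors form an
  orthogonal basis of this module, which proves (1).  For (2), let $W$
  be any non-zero term in the expansion of $U$ in this basis.
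\end{proof}

\subsection{Examples}\label{sec:examples}

In this subsection $k = \Z$.  We prove that $\cU(M) = \cS(M)$ for
several families of Fano manifolds, all of which have torsion free
homology.  Flag manifolds and Grassmannians carry their invariant
monotone K\"ahler forms, and complete intersections carry the
Fubini--Study form.  The \emph{codegree} of a class of degree $j$ is
$2n-j$; it is additive in products.

\begin{fact}[McDuff and Tolman \cite{mcduff.tolman}]\label{fact:mt}
  Suppose that the Hamiltonian of a circle action attains its maximum
  along $Z \subset M$, and that the action is semifree near $Z$.  Then
  $\cS(M)$ contains an element of the form
  $[Z] + \sum_{\omega(A)>0} a_A\, e^{-A}$.  If $M$ is a toric Fano
  manifold, then $\cS(M)$ contains the class of each toric divisor.
\end{fact}

\begin{prop}\label{prop:toricflag}
  If $M$ is a monotone product of toric manifolds and manifolds
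  $\Fl(r)$ of complete flags in $\C^r$, then $\cU(M) = \cS(M)$.
\end{prop}
\begin{proof}
  Consider the following condition.
  \begin{itemize}
  \item[($*$)] $\QH(M) \otimes \Q$ is obtained from a polynomial ring
    over $\Q$ by inverting finitely many irreducible polynomials, each
    of which is a rational multiple of an element of $\cS(M)$.
  \end{itemize}
  If ($*$) holds, then unique factorization shows that any
  $u \in \cU(M)$ equals $cS$ with $c \in \Q$ and $S \in \cS(M)$.
  Since $c[M] = uS^{-1}$ is a unit over $\Z$, we have $c = \pm1$.
  Condition ($*$) passes to products, because
  $\QH(M \times M') = \QH(M) \otimes_\Z \QH(M')$ and
  $S(\ell \times \id) = S(\ell) \otimes [M']$.  It remains to check it
  for each type of factor.

  Let $M$ be toric, with toric divisor classes $x_1,\dots,x_s$.  By
  Batyrev's presentation \cite{batyrev}, see also
  \cite[\S5]{mcduff.tolman}, the ring $\QH(M) \otimes \Q$ is the
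  quotient of $\Q[x_1^{\pm1},\dots,x_s^{\pm1}]$ by the linear
  relations among the divisor classes, where
  $e^{-A} = \prod_i x_i^{x_i \cdot A}$.  It is thus the symmetric
  algebra of $H_{2n-2}(M,\Q)$ with the non-zero linear forms $x_i$
  inverted, and ($*$) follows from Fact~\ref{fact:mt}.

  Let $M = \Fl(r)$.  Set $D_{a,b} = \det(h_{b+j-i})_{a \times a}$,
  where $h_1, h_2, \dots$ are variables, $h_0 = 1$, and $h_j = 0$ for
  $j < 0$.  Write $\Delta_i = D_{i,r-i}$, so that
  $\Delta_0 = \Delta_r = 1$.  The theorem of Kostant and Peterson, in
  the form given in \cite{lam.shimozono}, provides an isomorphism
  \[
    \QH(M) \otimes \Q \cong
    \Q[h_1,\dots,h_{r-1}][\Delta_1^{-1},\dots,\Delta_{r-1}^{-1}]
  \]
  that sends the $r-1$ quantum parameters to the elements
  $\Delta_{i-1}\Delta_{i+1}/\Delta_i^2$.

  We check that $D_{a,b}$ is irreducible for $a,b \geq 1$.  It is
  linear in $h_{a+b-1}$ with coefficient $\pm D_{a-1,b-1}$.  This
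  coefficient is $\pm1$ if $a = 1$ or $b = 1$.  Otherwise it is
  irreducible by induction, and it suffices to show that it does not
  divide $D_{a,b}$.  If $h_j$ is given the weight $j^2$, then the part
  of $D_{a,b}$ of lowest weight is $h_b^a$, which is not divisible by
  $h_{b-1}^{a-1}$.  This proves the claim, and also shows that the
  polynomials $\Delta_1,\dots,\Delta_{r-1}$ are pairwise
  non-proportional.

  The units of $\QH(M) \otimes \Q$ modulo $\Q^\times$ thus form a
  lattice with basis $\Delta_1,\dots,\Delta_{r-1}$.  The elements
  $e^A$ form a sublattice of index $r$, the determinant of the Cartan
  matrix of type A$_{r-1}$.  Let $\ell_j$ be the circle action that
  scales the first $j$ coordinates of $\C^r$.  It is semifree and
  homotopic to $\ell_1^j$.  For $0 < j < r$ its maximum is a proper
  complex submanifold, so Fact~\ref{fact:mt} shows that $S(\ell_1)^j$
  is not a rational multiple of any $e^A[M]$.  Hence $\cS(M)$ meets
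  all $r$ cosets of the sublattice, which proves ($*$).
\end{proof}

In the remaining examples $\Gamma \cong \Z$.  We let $N$ be the value
of $c_1$ on a line, and we let $R$ be the ring obtained from $\QH(M)$
by setting every $e^A$ equal to $1$.  It is graded by codegree modulo
$2N$, and its homogeneous units are the elements of $\cU(M)$ modulo
the factors $e^A$.

\begin{prop}\label{prop:ci}
  If $M \subset \bP^{n+s}$ is a smooth complete intersection of
  complex dimension $n \geq 3$ and index $N > n/2$, then
  $\cU(M) = \cS(M)$.
\end{prop}
\begin{proof}
  Projective space is toric, so we may assume that $M$ has degrees
  $d_1,\dots,d_s \geq 2$ with $s \geq 1$.  Set $d = \prod d_i$,
  $D = \prod d_i^{d_i}$, and $\delta = \sum(d_i-1) = n+1-N$.  Our
  assumption says that $n \geq 2\delta-1$.  In this range Beauville
  \cite{beauville} proved that $R \otimes \Q$ is generated by the
  hyperplane class $h$ and the primitive classes $\alpha$ of codegree
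  $n$, with relations
  \[
    h^{n+1} = D h^\delta \,, \qquad h\alpha = 0 \,, \qquad
    \alpha\alpha' = \tfrac1d (\alpha|\alpha')\,(h^n - D h^{\delta-1}) \,.
  \]
  Here $(\alpha|\alpha')$ is the intersection number.  There is a
  character $\chi_1 : R \to \C$ with $\chi_1(h)^N = D$ and
  $\chi_1(\alpha) = 0$.  There is also a character $\chi_0$ with
  $\chi_0(h) = 0$.  It vanishes on the primitive classes unless $M$ is
  a quadric of even dimension, in which case they span a line and
  $\chi_0(\alpha)$ is obtained by taking a square root.

  Since $n < 2N \leq 2n$, the part $R_0$ of codegree zero has a
  $\Z$-basis $\{1,y\}$, where $dy$ is the classical $N$-th power of
  $h$.  In $R$ we have $h^N - dy \in \Z$.  The values $\chi_i(y)$ are
  therefore rational, hence integers, and
  $\chi_1(y) - \chi_0(y) = D/d$.  If $a+by$ is a unit, then both
  characters take values $\pm1$ on it, so $bD/d \in \{0,\pm2\}$.

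  If $M$ is not a quadric, then $D/d \geq 4$ and the only units of
  $R_0$ are $\pm1$.  Moreover $\chi_0$ vanishes in all non-zero
  codegrees, so there are no other homogeneous units.

  If $M$ is a quadric, then $R_0$ has at most four units.  Write $M$
  as $z_0z_1 + \sum_{j \geq 2} z_j^2 = 0$.  The action
  $(tz_0,t^{-1}z_1,z_2,\dots)$ has an isolated maximum near which it
  is semifree.  By Fact~\ref{fact:mt} it gives a unit of $R_0$ other
  than $\pm1$, so all four units come from $\cS(M)$.  For odd $n$ we
  conclude as before.  For even $n$ the character $\chi_0$ vanishes
  outside codegrees $0$ and $n$, so it suffices to find one element of
  $\cS(M)$ of codegree $n$.  Write $M$ as $\sum z_jw_j = 0$ and apply
  Fact~\ref{fact:mt} to the action $(tz,w)$, whose maximum is a linear
  space of complex dimension $n/2$.
\end{proof}

\begin{prop}\label{prop:grass}
  Let $M = \Gr(m,r)$.  Every element of $\cU(M)$ whose image in $R$
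  has finite order belongs to $\cS(M)$.  If $r = 6$, then
  $\cU(M) = \cS(M)$.
\end{prop}
\begin{proof}
  We use the following facts from \cite{rietsch}.  The ring
  $R \otimes \C$ is semisimple.  Its characters send a Schubert class
  $[X^\mu]$ to the Schur polynomial $s_\mu(z_1,\dots,z_m)$, where the
  $z_i$ are distinct roots of $z^r = (-1)^{m+1}$.  Its primitive
  idempotents are orthogonal for the Hermitian form in which the
  Schubert basis is orthonormal.

  It follows that multiplication by an element $u \in R$ of finite
  order is unitary.  Thus $u = u \cdot 1$ is an integer vector of
  length one, and after a change of sign we have $u = [X^\mu]$.  By a
  lemma of Buch and Wang \cite[\S2.2]{buch.wang}, a Schubert class of
  finite order multiplies each Schubert class to a multiple of a
  single Schubert class.  Encode $\mu$ by an $m$-element subset of
  $\Z/r\Z$.  By the quantum Pieri formula \cite{bertram}, the product
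  of $[X^\mu]$ with the divisor class has one term for each maximal
  cyclic interval in this subset.  The subset is therefore a single
  interval, which means that $[X^\mu]$ is a power of $[X^{(1^m)}]$ in
  $R$ \cite[\S3.5]{buch.wang}.  The class $[X^{(1^m)}]$ of
  $\Gr(m,r-1)$ lies in $\cS(M)$ by Fact~\ref{fact:mt}, applied to the
  rotation of one coordinate; there are no further terms because
  $m < r = N$.

  Now let $r = 6$ and let $u \in R$ be a unit of codegree $2j$.  Every
  character sends $u$ to $z_1^j$ times a unit of $\Z[\zeta]$, where
  $\zeta$ is a primitive sixth root of unity.  All such units are
  roots of unity, so $u$ has finite order.
\end{proof}

\section{Diffeomorphisms close to the identity}\label{sec:small}

We return to an arbitrary simply connected monotone manifold $M$ and a
base ring $k$ as in Section~\ref{sec:units}.  Give $Y = M \times M$
the product metric.  Let $\wt\varphi \in \tHam(M)$ satisfy
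$d(\varphi,\id) < \eps$, and set
\[
  \Pi = \wt\varphi \times \wt\varphi^{-1} \in \tHam(Y) \,.
\]
We assume throughout that $\eps$ is sufficiently small.  The required
bound on $\eps$ and the constants $C_1, C_2, C_3$ depend only on
$(M,\omega)$ and the metric.

\subsection{Fixing a ball}

The following construction is due to Buhovsky, Humili\`ere, and
Seyfaddini \cite{bhs}.  We include the proof in order to record that
the bounds are linear in $\eps$.

\begin{lemma}\label{lemma:ball}
  There is an open ball $B \subset Y$, independent of $\wt\varphi$ and
  $\eps$, and a factorization $\Pi = \wt\theta\wt\psi$ such that
  {\rm(1)} $\wt\theta$ is generated by a Hamiltonian of absolute value
  at most $C_1\eps$, {\rm(2)} $d(\psi,\id) \leq C_1\eps$, and {\rm(3)}
  $\psi$ is the identity on $B$.
\end{lemma}
\begin{proof}
  Let $\tau$ interchange the factors of $Y$.  In the square of a
  Darboux chart of $M$, the map $\tau$ is linear and unitary.  It is
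  therefore the time-one map of a quadratic Hamiltonian whose flow
  preserves the round balls about the origin.  Cutting off this
  function gives an autonomous Hamiltonian $G$ on $Y$ whose flow
  $\sigma_t$ satisfies $\sigma_1 = \tau$ on such a ball $B'$.  Let $B$
  be the ball of half the radius.

  Set $\Phi = \varphi \times \id$, let $\wt\theta$ be the class of the
  path $\Phi\sigma_t\Phi^{-1}\sigma_t^{-1}$, and set
  $\wt\psi = \wt\theta^{-1}\Pi$.  The path is generated by
  \[
    (G \circ \Phi^{-1} - G) \circ (\Phi\sigma_t\Phi^{-1})^{-1} \,.
  \]
  This function has mean value zero, and (1) follows because $G$ is
  Lipschitz.  If $L$ is a Lipschitz constant for $\sigma_1$, then
  $d(\theta,\id) \leq (1+L)\eps$, which implies (2).  Finally, we have
  $\varphi \times \varphi^{-1} = \Phi\tau\Phi^{-1}\tau^{-1}$.  For
  $y \in B$ both $\tau^{-1}(y)$ and $\Phi^{-1}\tau^{-1}(y)$ lie in
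  $B'$, so $\theta(y) = (\varphi \times \varphi^{-1})(y)$.  This
  proves (3).
\end{proof}

\subsection{The cycle at the maximum}

Choose a Morse function $F_0$ on $Y$ that has a unique critical point
$x$ of index $4n = \dim Y$ and no critical point of index $4n-1$.  For
$n \geq 2$ such a function exists because $Y$ is simply connected of
dimension at least $8$ \cite[\S8]{milnor}.  For $n = 1$ we have
$M = S^2$ and can use the sum of two height functions.  After
composing with a diffeomorphism and adding a constant, we may assume
that all critical points lie in $B$ and that $F_0$ has mean value
zero.

The Hamiltonian vector field of $F_0$ has no zeros on the compact set
$Y \smallsetminus B$.  We can therefore choose $C_2$ so that the
time-one map $f$ of $F = C_2 \eps F_0$, as well as its inverse, moves
each point of $Y \smallsetminus B$ by more than $C_1\eps$.  Let
$\wt f \in \tHam(Y)$ be generated by $F$.  Since $\eps$ is small, the
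$1$-periodic orbits of $F$ and $2F$ are their critical points, these
are non-degenerate with degree equal to the Morse index, and
\begin{equation}\label{eqn:osc}
  \max F - \min F < \la/4 \,.
\end{equation}
Set
\[
  \wt\chi_+ = \wt f \wt\psi \qquad\text{and}\qquad
  \wt\chi_- = \wt\psi^{-1} \wt f \,,
\]
so that $\wt\chi_+ \wt\chi_- = \wt f^{\,2}$.  We represent
$\wt\chi_\pm$ by concatenating the flow of $F$ with a path $\psi_t$
that represents $\wt\psi$, or with the reverse of this path.

\begin{lemma}\label{lemma:cycle}
  The complex $\CF(\wt\chi_\pm)$ has a $\Lambda_Y$-basis $\{y_\pm\}$
  indexed by the critical points $y$ of $F$.  There are constants
  $a \in \R$ and $m \in \Z$ such that $y_\pm$ has action $F(y) \pm a$
  and degree $\ind(y) \pm 2m$.  The generators $x_+$ and $x_-$ are
  cycles.
\end{lemma}
\begin{proof}
  A point $y$ is fixed by $\chi_\pm$ if and only if
  $\psi(y) = f^{\mp1}(y)$.  This is impossible outside $B$ by the
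  choice of $C_2$, and inside $B$ it means that $y$ is a critical
  point of $F$.  Near such a point we have $\chi_\pm = f$, so all
  fixed points are non-degenerate.

  The loops $t \mapsto \psi_t(y)$ for $y \in B$ form a family of
  periodic orbits parametrized by a ball, and we cap them smoothly in
  $y$.  They are critical points of the action functional, so they
  have a common action $a$.  The linearized flow along each of them is
  a loop of symplectic matrices, whose Maslov index is independent of
  $y$.  Concatenation with this loop changes the degree by a constant
  $2m$.  For the reversed path with the reversed cappings, both
  constants change sign.  Since actions and indices add under these
  concatenations, we obtain the stated formulas.

  Suppose that $e^A y_\pm$ occurs in the differential of $x_\pm$.
  Then $\ind(y) + 2c_1(A) = 4n-1$.  The index of $y$ is odd and
  different from $4n-1$, so $c_1(A) > 0$.  Monotonicity gives
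  $\omega(A) \geq \la$.  By \eqref{eqn:osc} the action of $e^A y_\pm$
  then exceeds that of $x_\pm$, a contradiction.
\end{proof}

The next proof uses the contribution of a constant solution to the
pair-of-pants product.  Such contributions are analyzed in a related
setting in \cite{seidel:pants}.

\begin{prop}\label{prop:unit}
  The class $U = [x_+]$ is a homogeneous unit of $\QH(Y)$, and we have
  $\gamma_U(\Pi) \leq C_3\eps$ for every specialization.
\end{prop}
\begin{proof}
  We claim that, for a suitable choice of Floer data, the product
  satisfies
  \begin{equation}\label{eqn:product}
    x_+ * x_- = \pm e^{A_0} x \quad\text{in } \CF(\wt f^{\,2}) \,,
    \qquad\text{where } \omega(A_0) = 0 \,.
  \end{equation}

  Let $\Sigma$ be the pair of pants.  The product counts
  pseudoholomorphic sections of $\Sigma \times Y$, with respect to a
  Hamiltonian connection that is given by our three Hamiltonians on
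  the ends.  We first use a flat connection.  To construct it, put the
  paths representing $\wt\chi_+$ and $\wt\chi_-$ on the two loops of a
  figure eight and pull back along a retraction of $\Sigma$.  On the
  outgoing end, continue with a homotopy with fixed endpoints from the
  concatenated path to the flow of $2F$.  The point $x$ is fixed by
  both monodromies $\chi_+$ and $\chi_-$, so it defines a horizontal
  section $w_0$ asymptotic to the three orbits through $x$.

  For a flat connection, the energy of a solution is the sum of the
  input actions minus the output action.  The inputs $x_+$ and $x_-$
  have total action $2F(x)$.  A solution of energy zero is horizontal,
  so it is determined by one input and must be $w_0$.  The capped
  output of $w_0$ has the form $e^{A_0}x$, and $\omega(A_0) = 0$
  because the energy vanishes.  Then $c_1(A_0) = 0$, and the Fredholm
  index of $w_0$ is
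  \[
    (4n+2m) + (4n-2m) - 4n - \dim Y = 0 \,.
  \]

  The section $w_0$ is regular.  Indeed, the vertical tangent bundle
  along $w_0$ carries a flat symplectic connection $\nabla$, and since
  $w_0$ is horizontal, the linearized operator is
  $\xi \mapsto (\nabla\xi)^{0,1}$.  An element $\xi$ of its kernel
  decays exponentially on the ends.  In a local holomorphic coordinate
  $s+it$ its energy density is
  \[
    \omega(\nabla_s\xi,\nabla_t\xi)\, ds \wedge dt =
    \tfrac12\, d\big(\omega(\xi,\nabla\xi)\big) \,,
  \]
  where the equality uses flatness.  Stokes' theorem gives
  $\nabla\xi = 0$, and the decay gives $\xi = 0$.  An injective
  operator of index zero is surjective.

  Now take a sequence of regular Floer data that agree with the flat
  data outside a fixed compact subset of $\Sigma$ and converge to
  them.  The energy formula holds for these data up to a curvature
  term that tends to zero.  An output $e^A y$ of $x_+ * x_-$ satisfies
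  $\ind(y) + 2c_1(A) = 4n$.  If $y \neq x$, then $\omega(A) \geq \la$,
  and \eqref{eqn:osc} shows that the output action exceeds
  $2F(x) + \la/2$.  This cannot happen far out in the sequence.  If
  $y = x$, then $\omega(A) = 0$, so the energy tends to zero along the
  sequence.  Neither bubbling nor breaking is then possible, and by
  Gromov--Floer compactness all such solutions converge to $w_0$.
  Since $w_0$ is regular of index zero, the implicit function theorem
  shows that there is exactly one of them.  This proves
  \eqref{eqn:product}.

  The unique maximum $x$ of the small Morse function $2F$ represents
  the class $[Y]$.  Since $U$ has even degree, \eqref{eqn:product}
  shows that it is a unit, and that $U^{-1}$ is represented by
  $\pm e^{-A_0} x_-$.  These cycles survive any specialization, so
  \[
    c(U,\wt\chi_+) + c(U^{-1},\wt\chi_-) \leq
    (F(x)+a) + (F(x)-a) = 2F(x) \,.
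  \]
  We have $\wt\chi_+ = \wt f\,\wt\theta^{-1}\Pi$ and
  $\wt\chi_- = \Pi^{-1}\wt\theta\,\wt f$.  Fact~\ref{fact:floer}(c)
  and Lemma~\ref{lemma:ball} therefore give
  $\gamma_U(\Pi) \leq 4\max|F| + 2C_1\eps$, which is a constant
  multiple of $\eps$.
\end{proof}

\subsection{Splitting the unit}

The homomorphism $\Lambda_Y \to \Lambda$ given by
$e^{(A,A')} \mapsto e^{A+A'}$ induces a homomorphism of graded rings
\[
  \pi : \QH(Y) \to \QH(M) \otimes_\Lambda \QH(M) \,.
\]
Every standard specialization for $Y$ factors through it.

\begin{lemma}\label{lemma:split}
  If $\wt\varphi$ is non-degenerate, then $\pi(U) = u \otimes v$ for
  some $u,v \in \cU(M)$.
\end{lemma}
\begin{proof}
  Use an injective specialization for $Y$.  By
  Lemma~\ref{lemma:kunneth}(2) there is a non-zero pure tensor $W$ of
  the same degree as $U$ such that $c(W,\Pi) \leq c(U,\Pi)$.
  Fact~\ref{fact:floer} and Proposition~\ref{prop:unit} give
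  \[
    \nu(U^{-1}W) \leq c(U^{-1},\Pi^{-1}) + c(W,\Pi) \leq C_3\eps < \la \,.
  \]
  Thus $U^{-1}W$ involves no positive powers of $q$.  It has degree
  $\dim Y$, so it involves no negative powers either, and it must be a
  non-zero scalar multiple of $[Y]$.  Hence $U$ is a pure tensor in
  $\QH_K(Y)$.

  Choose a homogeneous basis $\{b_i\}$ of $H_*(M,k)$ and write
  $U = \sum U_{ij}\, b_i \otimes b_j$.  We have shown that the matrix
  $(U_{ij})$ has rank one.  Since $\Lambda_Y$ is a unique
  factorization domain, we can write $U_{ij} = u_i v_j$ with
  $u_i, v_j \in \Lambda_Y$.  Factors of a non-zero homogeneous element
  in a graded domain are homogeneous, so $\sum u_i b_i$ and
  $\sum v_j b_j$ are homogeneous.  Let $u$ and $v$ be their images in
  $\QH(M)$.  Then $\pi(U) = u \otimes v$.

  Up to sign, the determinant of left multiplication by $u \otimes v$
  is a positive power of the product of the determinants of left
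  multiplication by $u$ and by $v$.  Since $\pi(U)$ is a unit, both
  determinants are units of $\Lambda$, so $u$ and $v$ are units.
\end{proof}

\subsection{Main results}

All our continuity statements are consequences of the next theorem.

\begin{thm}\label{thm:main}
  Let $M$ be a closed, simply connected, monotone symplectic manifold
  with a Riemannian metric.  There are constants $C, \eps_0 > 0$ with
  the following property.  Let $k$ be a field, or let $k = \Z$ if
  $H_*(M,\Z)$ is torsion free.  If $\wt\varphi \in \tHam(M)$ satisfies
  $d(\varphi,\id) < \eps \leq \eps_0$, then there is a homogeneous
  unit $u \in H_*(M,k) \otimes k[\Gamma]$ such that
  \[
    c(u,\wt\varphi) + c(u^{-1},\wt\varphi^{-1}) \leq C\eps
  \]
  for every standard specialization.  Consequently all non-zero
  classes $a \in \QH_K(M)$ satisfy
  $|c(a,\wt\varphi) - c(u,\wt\varphi) - \nu(u^{-1}a)| \leq C\eps$.
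\end{thm}
\begin{proof}
  Suppose first that $\wt\varphi$ is non-degenerate, and let $u$ and
  $v$ be given by Lemma~\ref{lemma:split}.  Then
  $\pi(U^{-1}) = \pm u^{-1} \otimes v^{-1}$, so
  Lemma~\ref{lemma:kunneth}(1) and Proposition~\ref{prop:unit} give
  \[
    \gamma_u(\wt\varphi) + \gamma_v(\wt\varphi^{-1}) = \gamma_U(\Pi)
    \leq C_3\eps \,.
  \]
  The second term is non-negative by Lemma~\ref{lemma:control}(1), so
  $\gamma_u(\wt\varphi) \leq C_3\eps$.

  In general, compose $\wt\varphi$ with the flow of a $C^2$-small
  Hamiltonian of absolute value at most $\eps$, chosen so that the
  result is non-degenerate and still has distance less than $\eps$
  from the identity.  By Fact~\ref{fact:floer}(c), the unit of the
  perturbed element works for $\wt\varphi$ with $C = C_3+2$.  The last
  assertion is Lemma~\ref{lemma:control}(1).
\end{proof}

\begin{cor}\label{cor:barcode}
  Let $M$ be a closed, simply connected, monotone symplectic manifold.
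  Over every field, all $\varphi,\varphi' \in \Ham(M)$ with
  $d(\varphi,\varphi') < \eps_0$ satisfy
  \[
    \dbot(\cB(\varphi),\cB(\varphi')) \leq
    \tfrac12 C\, d(\varphi,\varphi') \,.
  \]
\end{cor}
\begin{proof}
  Let $k$ be the given field.  Apply Theorem~\ref{thm:main} and
  Lemma~\ref{lemma:control}(2) to a lift of $\varphi'\varphi^{-1}$,
  and let $\eps$ decrease to $d(\varphi,\varphi')$.
\end{proof}

\begin{cor}\label{cor:norm}
  Let $M$ be one of the following.\smallskip

  \noindent{\rm(a)} A monotone product of toric manifolds and complete
  flag manifolds $\Fl(r)$.\smallskip

  \noindent{\rm(b)} A smooth complete intersection of complex
  dimension $n \geq 3$ and index greater than $n/2$.\smallskip

  \noindent{\rm(c)} A Grassmannian $\Gr(m,6)$.\smallskip

  \noindent Then, over every field, all
  $\varphi,\varphi' \in \Ham(M)$ with $d(\varphi,\varphi') < \eps_0$
  satisfy
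  \[
    |\gamma(\varphi)-\gamma(\varphi')| \leq \gamma(\varphi'\varphi^{-1})
    \leq C\, d(\varphi,\varphi') \,.
  \]
  The same holds for any simply connected monotone $M$ with torsion
  free homology such that $\cU(M) = \cS(M)$ over $\Z$.
\end{cor}
\begin{proof}
  The first inequality holds because $\gamma$ is symmetric and
  subadditive.  For the second, apply Theorem~\ref{thm:main} with
  $k = \Z$ to a lift of $\varphi'\varphi^{-1}$.  The resulting unit
  lies in $\cS(M)$ by Propositions~\ref{prop:toricflag},
  \ref{prop:ci}, and~\ref{prop:grass}.  Lemma~\ref{lemma:control}(3)
  then gives $\gamma(\varphi'\varphi^{-1}) \leq C\eps$ whenever
  $d(\varphi,\varphi') < \eps \leq \eps_0$.
\end{proof}

A \emph{Hamiltonian homeomorphism} is a homeomorphism of $M$ that is a
uniform limit of Hamiltonian diffeomorphisms.  The \emph{boundary
  depth} is the supremum of the lengths of the finite bars in the
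barcode.

\begin{cor}\label{cor:homeo}
  On a closed, simply connected, monotone symplectic manifold, the
  barcode and the boundary depth extend uniquely to $C^0$-continuous
  functions on the group of Hamiltonian homeomorphisms.  So does the
  spectral norm on the manifolds of Corollary~\ref{cor:norm}.
\end{cor}
\begin{proof}
  By the two preceding corollaries, these functions are uniformly
  continuous and take values in complete spaces.
\end{proof}

\begin{example}\label{example:gr25}
  Let $M = \Gr(2,5)$ and use the ring $R$ of
  Section~\ref{sec:examples}.  Its part of codegree zero has the basis
  $1$ and $y = [X^{(3,2)}]$, and the quantum Pieri formula gives
  \[
    y^2 = y + 1 \,.
  \]
  Thus $y$ is a homogeneous unit of infinite order, while the loops in
  $\mathrm{PU}(5)$ only produce units of order dividing five.  This
  shows that the classification argument of
  Proposition~\ref{prop:grass} does not extend to all Grassmannians.
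  Barcodes on $\Gr(2,5)$ are $C^0$-continuous by
  Corollary~\ref{cor:barcode}, but we do not know whether a unit of
  infinite order can occur in Theorem~\ref{thm:main}, or whether the
  spectral norm of this manifold is $C^0$-continuous.
\end{example}

\end{document}
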